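# Distributed random spanning tree generation at and below the $\sqrt n$ barrier

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a CONGEST algorithm that samples a random spanning tree of a weighted $n$-vertex network, with inverse-polynomial total variation error, in $\tilde O(D+H^{1/3}+(n^4H)^{1/11})$ expected rounds. Here $D$ is the hop diameter and $H$ is the largest commute time. On sparse unweighted networks the bound is $\tilde O(n^{5/11}D^{1/11}+D)$, which for small $D$ is polynomially less than the cost of a minimum spanning tree. We also give an $n^{o(1)}(\sqrt n+D)$-round algorithm for all networks. The best previous bound was $\tilde O(\sqrt m\,D)$, for unweighted networks with $m$ edges. A lower bound shows that our second algorithm is optimal up to the $n^{o(1)}$ factor, and that $H=n^{3/2}$ is the threshold at which $\sqrt n$ rounds become necessary.

Our algorithms reveal the tree gradually by reweighting the edges. To get below $\sqrt n$, we design a Laplacian solver whose cost depends on the number of small eigenvalues, and we prove that the reweighted graphs have few of them. The proof combines a martingale for effective resistances with a bound on distances in random spanning trees of arbitrary graphs.

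## 1 Introduction

This paper determines, up to subpolynomial factors, the worst-case number of rounds needed for the following task:

> A connected network $G$ has conductances $\{c_e\}$ on its edges. By exchanging $O(\log n)$-bit messages along edges, select a spanning tree $T$ with probability proportional to $\prod_{e\in T}c_e$, so that each vertex learns its incident tree edges.

Sequential algorithms for this distribution go back to the random walks of Aldous, Broder and Wilson [Ald90, Bro89, Wil96]. Laplacian solvers brought the running time down to almost linear [KM09, Sch18], and exchange walks brought it down to nearly linear [ALO+21]. Much less is known in distributed models. The relevant work is of three kinds:

- **Random walks in the network.** Das Sarma, Nanongkai, Pandurangan and Tetali [DNPT13] sample an exactly uniform tree of an unweighted network in $\tilde O(\sqrt m\,D)$ rounds. To our knowledge this has remained the best general bound. Gillani and Bagchi [GB19] treat bounded-degree graphs, with a cost at least linear in the hitting time.
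- **All-to-all communication.** In the Congested Clique, Pemmaraju, Roy and Sobel [PRS25] use $\tilde O(n^{0.657})$ rounds and Anari and Haqi [AH26] use polylogarithmically many. The latter algorithm gathers $\tilde O(n)$ edges at one machine, which takes about $n$ rounds in a bounded-degree network.
- **Related global problems.** Minimum spanning trees require $\tilde\Omega(\sqrt n)$ rounds, even on sparse networks of logarithmic diameter [PR00, DHK+12]. Laplacian systems can be solved in $n^{o(1)}(\sqrt n+D)$ rounds [FGL+21], and faster on special topologies [ALH+23].

Throughout, conductances are integers between $1$ and $n^{O(1)}$. To *sample* means to output from a distribution within total variation distance $n^{-\kappa}$ of the target, for any fixed $\kappa$. Let $H$ be the maximum commute time of the random walk on $G$. For unweighted graphs, $H\le 2mD$. Our main result goes below the $\sqrt n$ barrier with no further assumption on the topology:

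**Theorem 1.1.** *A random spanning tree can be sampled in $\tilde O\big(D+H^{1/3}+(n^4H)^{1/11}\big)$ expected rounds. For unweighted networks with $O(n)$ edges, this is $\tilde O(n^{5/11}D^{1/11}+D)$.*

The terms involving $H$ are polynomially below $\sqrt n$ whenever $H\le n^{3/2-\Omega(1)}$. For larger $H$ we use the same algorithm with a different solver:

**Theorem 1.2.** *A random spanning tree can be sampled in $n^{o(1)}(\sqrt n+D)$ rounds.*

Both the threshold $n^{3/2}$ and the bound of Theorem 1.2 are best possible:

**Theorem 1.3.** *Consider any algorithm with total variation error at most $1/10$, possibly using shared randomness. Its expected number of rounds is*

- *(a) $\Omega(h^{1/3}/\log^2 n)$ on some weighted network with $D=O(\log n)$ and $H=O(h)$, for every $h\in[n,n^{3/2}]$;*
- *(b) $\Omega(n^{1/4}/\log^2 n)$ on some simple unweighted network with $O(n)$ edges and $D=O(\log n)$;*
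- *(c) $\Omega(D)$ on a weighted cycle.*

Parts (a) and (c) give the worst-case lower bound $\tilde\Omega(\sqrt n+D)$. We do not determine the exact exponent below the threshold. For sparse unweighted networks of logarithmic diameter, it lies between $1/4$ and $5/11$.

### 1.1 Other contributions

Our solver (Lemma 4.5 with Proposition 8.1) solves a system in the Laplacian of $G$ in $\tilde O(D+H^{1/3})$ rounds. We also prove the following statement about the geometry of random spanning trees, which involves no algorithm.

**Lemma 1.4.** *Let $T$ be a random spanning tree of $G$, let $1\le K\le n$, and let $x_0,\dots,x_K$ be independent uniform vertices. The smallest subtree of $T$ containing them has $\tilde O((nHK)^{1/3})$ edges in expectation.*

Its proof adapts to general graphs the third-moment argument that Lawler used for loop-erased walks on $\mathbb Z^d$ [Law91, Chapter 7].

## 2 Algorithm Overview

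### 2.1 Observing a hidden tree

Imagine that $T$ has already been drawn, and that each edge reports a noisy bit saying whether it belongs to $T$. Given the reports, $T$ is a random spanning tree for new weights. After polylogarithmically many reports, the tree edges are the heavy ones. This is a localization scheme in the sense of [CE22], and such schemes were used for parallel sampling in [AHL+23].

The network must generate the reports without knowing $T$. Their law is a product measure multiplied by a Laplacian determinant.

**Key Idea 2.1.** *This determinant is the Jacobian of a piecewise linear bijection of a torus. Inverting the bijection at a uniform point generates the reports, and takes $O(\log n)$ Laplacian solves.*

Other interpretations of the matrix-tree theorem in terms of volumes appear in [ABKS14, DP14]. Key Idea 2.1 and the solver of [FGL+21] give Theorem 1.2.

### 2.2 Solving systems in fewer than $\sqrt n$ rounds

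In $\tilde O(Q)$ rounds of neighbor communication, Chebyshev iteration handles all normalized eigenvalues above $1/Q^2$. We call the remaining eigenvectors *slow modes*.

**Key Idea 2.2.** *If there are about $Q$ slow modes, then fixing the potentials of $\tilde O(Q)$ terminals removes them. A leader can learn a preconditioner for the Schur complement onto the terminals from polylogarithmically many matrix-vector products.*

### 2.3 Counting slow modes

The input graph has at most about $H/Q^2$ slow modes. However, we solve systems in reweighted graphs, which gradually degenerate to a tree. A tree can have $n/Q$ slow modes, and this would force $Q=\sqrt n$.

We bound the number of slow modes by a sum of effective resistances weighted by degrees, and split each degree in two. The first part is the original degree. We control it by showing that effective resistances are martingales. Schild [Sch18] exploited this property for conditioning on individual edges, and we need a version for noisy reports. The second part comes from the heavy edges. We control it by routing along $T$ and applying Lemma 1.4.

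| Source | Number of slow modes | At most $Q$ when |
|---|---|---|
| Original degrees | $\tilde O(H/Q^2)$ | $Q\gtrsim H^{1/3}$ |
| Heavy edges | $\tilde O((n^4H)^{1/3}/Q^{8/3})$ | $Q\gtrsim (n^4H)^{1/11}$ |

## 3 Preliminaries

**The model.** Each vertex knows $n$, a polynomial bound on the conductances, and its incident edges. In $O(D)$ rounds the network elects a leader and builds a BFS tree. The leader can then compute a sum in $\tilde O(D)$ rounds, or exchange $k$ numbers with the vertices in $\tilde O(k+D)$ rounds. "With high probability" means with probability $1-n^{-\kappa'}$, for a constant $\kappa'$ of our choice.

**Laplacians and resistances.** For positive weights $w$, let $W=\operatorname{diag}(w)$ and $L_w=B^\top WB$, where $B$ is the signed incidence matrix. Let $Z(w)=\sum_T\prod_{e\in T}w_e$, and let $\mathcal T_w$ be the corresponding distribution on spanning trees. Write $R_w(u,v)$ for effective resistance, and $R_w(v,C)$ for the resistance from $v$ to a set $C$. We use Rayleigh monotonicity and the following facts [LP16]:

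- The determinant of $L_w$ on $\mathbf 1^\perp$ is $nZ(w)$.
- $R_w(u,v)=Z_{uv}(w)/Z(w)$, where $Z_{uv}$ is the multilinear generating polynomial of two-component spanning forests that separate $u$ from $v$.
- $\Pr_{T\sim\mathcal T_w}[e\in T]=w_eR_w(e)$.
- (Wilson's algorithm) $\mathcal T_w$ can be generated by starting from a root and repeatedly adding the loop erasure of a walk from any vertex to the current tree.

Let $d_v$ be the weighted degree of $v$ under $c$, let $\mathrm{vol}=\sum_vd_v$, and let $R=\max_{u,v}R_c(u,v)$. Then $H=\mathrm{vol}\cdot R$. Since $\sum_ec_eR_c(e)=n-1$, we have $H\ge n$.

**Solvers.** A *Laplacian solve* computes $L_w^+b$ to inverse-polynomial relative accuracy, with $b$ and the answer stored at the vertices. All weights that we use lie between $n^{-O(1)}$ and $n^{O(1)}$, so they can be rescaled and rounded to polynomially bounded integers with negligible error.

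**Theorem 3.1** ([FGL+21, Theorem 1]). *For polynomially bounded weights, a Laplacian solve can be performed with high probability in $n^{o(1)}(\sqrt n+D)$ rounds.*

Chebyshev iteration solves a positive definite system with eigenvalues in $[q^{-2},3]$ to accuracy $\epsilon$ using $O(q\log(1/\epsilon))$ multiplications. Our own routines use numbers with polylogarithmically many bits and run Chebyshev iteration to accuracy $2^{-\mathrm{polylog}(n)}$. This suffices because the Chebyshev recurrence amplifies rounding errors only polynomially, and the rest of our solver composes polylogarithmically many polynomially bounded operations.

**Sampling and sketching.** The Johnson–Lindenstrauss lemma says that $O(\log n)$ random sign vectors preserve any $n^{O(1)}$ fixed squared norms within any fixed relative error, with high probability. We also use the following matrix Chernoff bound.

**Theorem 3.2** ([SS11, Tro12]). *Let $A=\sum_if_if_i^\top$ be positive definite of dimension $n$. Keep each term independently with probability $p_i\ge\min(1,\beta\log n\cdot f_i^\top A^{-1}f_i)$ and divide it by $p_i$, where $\beta$ is a large constant. With high probability the resulting sum is $\succeq A/2$.*

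## 4 Components of the Algorithm and the Proofs of Theorems 1.1 and 1.2

This section states the three main components and combines them. They are proved in Sections 5, 6 and 8.

### 4.1 Reweighting the edges

**Definition 4.1 (Observations).** Fix weights $w$ and a set $F\subseteq E$. Draw $T\sim\mathcal T_w$. Independently for each $e\in F$, set $Y_e=3/2$ with probability $3/5$ if $e\in T$, and with probability $2/5$ if $e\notin T$. Otherwise set $Y_e=2/3$. For $e\notin F$, set $Y_e=1$. We call $Y$ an *observation of $F$ under $w$*.

Let $p$ be the product measure under which each coordinate in $F$ equals $3/2$ with probability $2/5$ and $2/3$ otherwise. Every coordinate has mean one under $p$. Products of weight vectors below are coordinatewise.

**Lemma 4.2.** *An observation has the following properties:*

- *(Law) $\Pr[Y=y]=p(y)Z(wy)/Z(w)$.*
- *(Posterior) Given $Y$, the tree has law $\mathcal T_{wY}$.*
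- *(Resistances) $\mathbf E[R_{wY}(u,v)]=R_w(u,v)$ for all $u,v$.*

*Proof.* Since $\frac25\cdot\frac32=\frac35$ and $\frac35\cdot\frac23=\frac25$,
$$\Pr[T=\tau,\ Y=y]=\frac{p(y)\prod_{e\in\tau}w_ey_e}{Z(w)}.$$
This gives the first two properties. By multilinearity,
$$\mathbf E[R_{wY}(u,v)]=\sum_y \frac{p(y)Z_{uv}(wy)}{Z(w)}=\frac{Z_{uv}(w)}{Z(w)}.\qquad\square$$

**Lemma 4.3.** *There is a routine $\mathtt{Observe}(w,F)$ that samples an observation, with any desired inverse-polynomial total variation error. It uses $O(\log n)$ Laplacian solves in $L_w$ and $\tilde O(1)$ further rounds.*

### 4.2 Solving the reweighted systems

**Definition 4.4 (Slow modes).** Let $\mu_v=\sum_{e\ni v}w_e$ and $M=\operatorname{diag}(\mu)$. Let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of $M^{-1/2}L_wM^{-1/2}$. Define
$$\delta_w(q)=\sum_{i=1}^n\frac1{1+q^2\lambda_i}.$$

This is a smoothed count of the eigenvalues below $1/q^2$. It decreases with $q$ and is at most $n$.

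**Lemma 4.5.** *There is a routine $\mathtt{Solve}$ that, with high probability, performs a Laplacian solve in*
$$\tilde O\Big(D+\min_{Q\ge1}\big(Q+\delta_w(Q)\big)\Big)$$
*rounds. It always stops within $\tilde O(n)$ rounds.*

### 4.3 The algorithm

Let $N$ be a sufficiently large power of $n$, in terms of $\kappa$ and the bound on the conductances. Let $J$ be a sufficiently large constant times $\log N$.

**Algorithm 1: $\mathtt{SampleTree}(G)$**

1. Set $w\gets c$.
2. For each *cap* $a=2,4,8,\dots,2^{\lceil\log_2N\rceil}$, run a *phase*, which repeats the following step $J$ times:
   - set $F\gets\{e:1/N<w_e<a\}$;
   - set $w\gets w\cdot\mathtt{Observe}(w,F)$.
3. Return $\{e:w_e\ge N\}$.

All weights stay in $[2/(3N),3N]$. In the *ideal run*, we draw $T\sim\mathcal T_c$ once and generate every $Y$ from this tree by the rule of Definition 4.1. By the "Posterior" property and induction, $T$ has law $\mathcal T_w$ given the history at every step. So the ideal weights have the same law as those of Algorithm 1 with an error-free $\mathtt{Observe}$.

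**Lemma 4.6.** *Conditioned on $T$, the ideal run has the following properties:*

- *(Independence) The weights of different edges evolve independently.*
- *(Martingales) $w_e$ is a martingale for $e\notin T$, and $1/w_e$ is a martingale for $e\in T$.*
- *(Progress) With probability $1-O(n\log N/N)$, at the end of every phase all edges of $T$ have weight at least that phase's cap.*

*Proof.* **Independence.** Whether $e\in F$ depends only on $w_e$ and the cap.

**Martingales.** For $e\in F$, both $\mathbf E[Y_e\mid e\notin T]$ and $\mathbf E[1/Y_e\mid e\in T]$ equal $\frac25\cdot\frac32+\frac35\cdot\frac23=1$.

**Progress.** Fix $e\in T$. By the maximal inequality for $1/w_e$, the weight ever falls to $1/N$ or below with probability at most $1/N$. If this never happens and $e$ ends a phase below the cap, then $e$ was in $F$ during all $J$ steps. In those steps $\log_{3/2}w_e$ follows a $\pm1$ walk with drift $1/5$, yet gains only $O(\log N)$. By Hoeffding's inequality this has probability at most $1/N$. Take a union bound over edges and phases. $\square$

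**Lemma 4.7.** *Let $Q=H^{1/3}+(n^4H)^{1/11}$. At every step of the ideal run, $\mathbf E[\delta_w(Q)]=\tilde O(Q)$.*

*Proof of Theorems 1.1 and 1.2.*

**Correctness.** In the ideal run, "Progress" gives every tree edge a final weight of at least $N$. By Markov's inequality, an edge $e\notin T$ has final weight at least $N$ with probability at most $c_e/N$. So the ideal run returns $T$ except with probability $O((n\log N+\mathrm{vol})/N)$. Run $\mathtt{Observe}$ with error $1/N$. There are $O(\log^2n)$ steps, so the real and ideal runs can be coupled to agree except with probability $O(\log^2n/N)$. For large enough $N$ the total error is below $n^{-\kappa}$.

**Rounds.** The algorithm performs $O(\log^3n)$ Laplacian solves. Using Theorem 3.1 for them proves Theorem 1.2. Using $\mathtt{Solve}$ instead, Lemmas 4.5 and 4.7 bound the expected cost of each by $\tilde O(D+Q)$. The event that the coupling or a solve fails contributes $o(1)$ to the expectation, since a solve never takes more than $\tilde O(n)$ rounds. This proves the first bound of Theorem 1.1. The second follows by substituting $H=O(nD)$. $\square$

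## 5 Sampling an observation

We prove Lemma 4.3. For $e\in F$, let $\chi_e:\mathbb R\to\mathbb R$ be the continuous $1$-periodic function with $\chi_e(0)=0$, slope $1/2$ on $(0,2/5)$, and slope $-1/3$ on $(2/5,1)$. For $e\notin F$, let $\chi_e=0$. For $s\in\mathbb R^E$, define
$$\chi(s)_e=\chi_e(s_e),\qquad Y(s)_e=1+\chi_e'(s_e),\qquad P=BL_w^+B^\top W.$$
If $s$ is uniform on $[0,1)^E$, then $Y(s)$ has law $p$. The matrix $P$ is an orthogonal projection for the norm $\|s\|_w^2=\sum_ew_es_e^2$.

**Proposition 5.1.** *For every $u\in\mathbb R^E$, the equation $s=u-P\chi(s)$ has a unique solution. If $u$ is uniform on $[0,1)^E$, then $s\bmod1$ has density $Z(wY(s))/Z(w)$.*

*Proof.* The map $s\mapsto u-P\chi(s)$ is a $1/2$-contraction in $\|\cdot\|_w$. Hence $\Psi(s)=s+P\chi(s)$ is a bijection of $\mathbb R^E$. It commutes with integer translations, so it induces a bijection of the torus $\mathbb R^E/\mathbb Z^E$.

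The torus splits into finitely many boxes on which $Y(s)$ is constant, and $\Psi$ is affine on each. With $X=\operatorname{diag}(Y(s))-I$, its Jacobian is
$$\det(I+BL_w^+B^\top WX)=\det\big(I+L_w^+(L_{wY(s)}-L_w)\big)=\frac{Z(wY(s))}{Z(w)}.$$
The last equality holds because the middle matrix fixes $\mathbf 1$ and acts as $L_w^+L_{wY(s)}$ on $\mathbf 1^\perp$. The change of variables formula gives the density of $\Psi^{-1}(u)$. $\square$

**Algorithm 2: $\mathtt{Observe}(w,F)$**

1. One endpoint of each edge draws $u_e$ uniformly from $[0,1)$. Set $s\gets u$.
2. Repeat $s\gets u-P\chi(s)$ for $O(\log n)$ iterations.
3. Return $Y(s)$.

*Proof of Lemma 4.3.*

**Law.** For the exact fixed point, Proposition 5.1 and the "Law" property of Lemma 4.2 show that $Y(s)$ is an observation.

**Accuracy.** The density in Proposition 5.1 equals $\mathbf E_{T\sim\mathcal T_w}\prod_{e\in T}Y(s)_e$. This is a mixture of product densities, so each $s_e\bmod 1$ has density at most $3/2$. Therefore some coordinate lies within $\xi$ of a breakpoint with probability at most $6m\xi$. Outside this event, any $\xi$-approximation of $s$ in the maximum norm determines $Y(s)$.

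The iteration halves the error in $\|\cdot\|_w$ each time, apart from the errors made in rounding $u$ and in the solves. These add up as a geometric series. As the weights are polynomially bounded above and below, $O(\log n)$ iterations with inverse-polynomial accuracy reach any inverse-polynomial $\xi$.

**Rounds.** Each iteration is one solve in $L_w$, together with multiplications by $B^\top W$ and $B$, which involve only neighbors. $\square$

## 6 Solving systems with few slow modes

We prove Lemma 4.5. Write $L=L_w$. The leader uses the following fact, a case of the matrix recovery results of Jambulapati et al. [JSS18, JLM+23]. Appendix A proves the form that we need.

**Lemma 6.1.** *Let $S$ be an unknown Laplacian of a connected graph on at most $n$ vertices, with nonzero eigenvalues in $[1/\Lambda,\Lambda]$ for a known $\Lambda=n^{O(1)}$. From $\tilde O(1)$ adaptive products with $S$, one can compute with high probability a Laplacian $\hat S$ with $\hat S/4\preceq S\preceq4\hat S$.*

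Define
$$A_q=L+M/q^2,\qquad \tau_v=\frac{\mu_v}{q^2}(A_q^{-1})_{vv}.$$
Then $0\le\tau_v\le1$ and $\sum_v\tau_v=\delta_w(q)$.

**Algorithm 3: $\mathtt{Solve}(w,b)$**

1. For $q=1,2,4,\dots$, compute estimates $\tilde\tau_v\le 1$ with $\tau_v\le\tilde\tau_v\le2\tau_v$. Stop when $\sum_v\tilde\tau_v\le q$.
2. Put each $v$ in the terminal set $C$ independently with probability $p_v=\min(1,\beta\tilde\tau_v\log n)$. Let $U=V\setminus C$.
3. The leader applies Lemma 6.1 to $S=L_{CC}-L_{CU}L_{UU}^{-1}L_{UC}$.
4. The leader solves $Sx_C=b_C-L_{CU}L_{UU}^{-1}b_U$ by Richardson iteration preconditioned with $\hat S$.
5. Set $x_U=L_{UU}^{-1}(b_U-L_{UC}x_C)$, and return $x$ minus its mean.

*Proof of Lemma 4.5.*

**Choosing $q$.** The eigenvalues of $M^{-1/2}A_qM^{-1/2}$ lie in $[q^{-2},3]$, and multiplication by $A_q$ involves only neighbors. So a system in $A_q$ takes $\tilde O(q)$ rounds.

Write $A_q=\Gamma^\top\Gamma$, where $\Gamma$ has a row $\sqrt{w_e}\,B_e$ for each edge and a row $(\sqrt{\mu_v}/q)\,e_v^\top$ for each vertex. Then $(A_q^{-1})_{vv}=\|\Gamma A_q^{-1}e_v\|^2$. As in [SS11], computing $A_q^{-1}\Gamma^\top g$ for $O(\log n)$ random sign vectors $g$ gives every vertex its estimate. The signs are generated locally.

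For any $Q\ge1$, the test in Step 1 succeeds once $q\ge Q+2\delta_w(Q)$. Hence the final $q$ is at most $2Q+4\delta_w(Q)$. It is always at most $2n$.

**Removing the slow modes.** With high probability $|C|=O(q\log n)$. Apply Theorem 3.2 to $A_q$, keeping all the edge terms. With high probability,
$$L+\sum_{v\in C}\frac{\mu_v}{q^2p_v}e_ve_v^\top\succeq\frac12\Big(L+\frac M{q^2}\Big).$$
For a vector $f$ that vanishes on $C$, this says $f^\top Lf\ge f^\top Mf/q^2$. In particular $C$ is nonempty, and a system in $L_{UU}$ takes $\tilde O(q)$ rounds.

**Solving on the terminals.** The Schur complement $S$ is the Laplacian of a connected graph on $C$. The form $x^\top Sx$ is the least energy of an extension of $x$ to $V$. So the nonzero eigenvalues of $S$ lie between the extreme nonzero eigenvalues of $L$, which are polynomially bounded above and below.

To multiply by $S$, the leader sends a vector to the terminals, the network solves one system in $L_{UU}$, and the terminals return their entries of the result. This takes $\tilde O(q+D)$ rounds. Steps 3 and 4 use $\tilde O(1)$ such products. Steps 4 and 5 are block Gaussian elimination, so the output is correct.

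Every loop has a preset length and $q,|C|\le2n$, which gives the unconditional bound of $\tilde O(n)$ rounds. $\square$

## 7 Bounding distances in a random spanning tree

We prove Lemma 1.4 and deduce that a small set of vertices is close in $T$ to most others.

In this section, a *walk* is the continuous-time chain that jumps across each incident edge $e$ at rate $c_e$. Its generator is $-L_c$, its stationary distribution is uniform, and its commute times are $nR_c(u,v)$. Its sequence of jumps is the usual weighted random walk, so it can be used in Wilson's algorithm. Let $\theta_U$ denote the hitting time of a set $U$.

### 7.1 Hitting a random set

**Proposition 7.1.** *For each $1\le j\le n$ there is a time $t=O(nR\log^2n/j)$ with the following property. A walk from any vertex misses $j$ independent uniform vertices up to time $t$ with probability at most $2/n^2$.*

*Proof.* Suppose first that $j<16\ln n$. From any start, the walk hits a given vertex within time $2nR$ with probability at least $1/2$. So $t=2nR\lceil2\log_2n\rceil$ works.

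Otherwise let $\alpha=16\ln n/j\le1$ and $t_0=\alpha nR$. The spectral decomposition of $L_c$ gives
$$\int_0^{t_0}\Pr_y[\text{at }y\text{ at time }s]\,ds\le\frac{t_0}n+(L_c^+)_{yy}\le2R.$$
Here $(L_c^+)_{yy}\le R$ by convexity, because $e_y-\mathbf 1/n$ is the average of the vectors $e_y-e_z$.

Let $\ell_y$ be the time spent at $y$ before $t_0$. By the Markov property, $\mathbf E\sum_y\ell_y^2\le4Rt_0$. So $\sum_y\ell_y^2\le 8Rt_0$ with probability at least $1/2$. In that case Cauchy–Schwarz shows that the walk visits at least $t_0/(8R)=\alpha n/8$ vertices.

Take $t=t_0\lceil2\log_2n\rceil$. The walk visits fewer than $\alpha n/8$ vertices by time $t$ with probability at most $n^{-2}$. If it visits at least that many, the $j$ random vertices all miss its range with probability at most $e^{-\alpha j/8}=n^{-2}$. $\square$

### 7.2 The length of one branch

*Proof of Lemma 1.4.* Let $V_j$ be the vertex set of the subtree of $T$ spanned by $x_0,\dots,x_{j-1}$. Call $V_{j+1}\setminus V_j$ the *branch* of $x_j$. It suffices to show that
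$$\mathbf E|V_{j+1}\setminus V_j|=\tilde O\big((nH/j^2)^{1/3}\big),\tag{1}$$
because summing over $j=1,\dots,K$ gives the lemma.

Fix $j$ and take $t$ from Proposition 7.1. Let $\omega$ be a walk from a uniform vertex and let $\sigma$ be exponential with mean $t$. Both are independent of everything else.

For $y\notin V_j$, let $U_y$ be the union of $V_j$ and the path in $T$ from $y$ to $V_j$. Given $V_j$ and this path, define
$$\begin{aligned}
h(y)&=\Pr[\omega\text{ first enters }U_y\text{ at }y],\\
h_t(y)&=\Pr[\omega\text{ first enters }U_y\text{ at }y,\text{ before time }\sigma],\\
g(y)&=\Pr[\text{a walk from }y\text{ avoids }U_y\setminus\{y\}\text{ until time }\sigma].
\end{aligned}$$
Set all three to zero for $y\in V_j$.

**Length in terms of $h_t$.** Run Wilson's algorithm with root $x_0$, in the order $x_1,\dots,x_{j-1},y,x_j$. The vertex $y$ lies on the branch of $x_j$ exactly when the last walk first enters $U_y$ at $y$. This has conditional probability $h(y)$.

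We have $\Pr[\sigma>t]=1/e$, and $U_y$ contains $x_0,\dots,x_{j-1}$. By Proposition 7.1,
$$\mathbf E|V_{j+1}\setminus V_j|=\sum_y\mathbf E\,h(y)\le e\sum_y\mathbf E\,h_t(y)+\frac2n.\tag{2}$$

**Hitting and escaping.** Fix $y\notin V_j$ and write $U=U_y$. Let $\phi(x)$ be the probability that a walk from $x$ first enters $U$ at $y$, before time $\sigma$. Let $\psi(x)=\Pr_x[\sigma<\theta_U]$.

Outside $U$ we have $(L_c+I/t)\phi=0$ and $(L_c+I/t)\psi=1/t$. On $U$ we have $\phi=e_y$ and $\psi=0$. Since $L_c$ is symmetric,
$$0=\langle\psi,(L_c+I/t)\phi\rangle=\langle\phi,(L_c+I/t)\psi\rangle=\frac1t\sum_{x\notin U}\phi(x)-\sum_zc_{yz}\psi(z).$$
Thus $nh_t(y)=1+t\sum_zc_{yz}\psi(z)$. Conditioning on whether $\sigma$ or the first jump from $y$ comes first gives
$$g(y)\ge\frac{1/t+\sum_zc_{yz}\psi(z)}{1/t+d_y}=\frac{h_t(y)}{b_y},\qquad\text{where }b_y=\frac{1+td_y}n.\tag{3}$$

**A third moment.** Let $\mathcal E$ be the event that $\omega$ first enters $V_{j+1}$ in the branch of $x_j$. We claim that $\Pr[\mathcal E]\le2/j$. This is trivial for $j=1$.

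For $j\ge2$ and each $i\le j$, consider the set of vertices lost from $V_{j+1}$ when $x_i$ is dropped from the list $x_0,\dots,x_j$. These sets are disjoint. Indeed, suppose that $v$ is lost for both $i$ and $i'$. Then the points other than $x_i$ lie in one component of $T-v$, and so do the points other than $x_{i'}$. A third point shows that these components coincide, contradicting $v\in V_{j+1}$. By exchangeability, $\Pr[\mathcal E]\le1/(j+1)$.

Now let $\mathcal E_y$ be the event that $y$ lies on the branch of $x_j$, and that before time $\sigma$ the walk $\omega$ visits $y$ but no other vertex of $U_y$. Each $\mathcal E_y$ is contained in $\mathcal E$. These events are disjoint, because for two vertices $y,y'$ of the branch, either $y'\in U_y$ or $y\in U_{y'}$.

By independence, the strong Markov property and the memorylessness of $\sigma$, we have $\Pr[\mathcal E_y]=\mathbf E[h(y)h_t(y)g(y)]$. Using $h\ge h_t$ and (3),
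$$\sum_y\frac{\mathbf E[h_t(y)^3]}{b_y}\le\frac2j.$$

**Combining the estimates.** Hölder's inequality and then Cauchy–Schwarz give
$$\sum_y\mathbf E\,h_t(y)\le\Big(\frac2j\Big)^{1/3}\Big(\sum_y\sqrt{b_y}\Big)^{2/3}\le\Big(\frac{2(n+t\cdot\mathrm{vol})}j\Big)^{1/3}.$$
Since $t\cdot\mathrm{vol}=\tilde O(nH/j)$ and $j\le n\le H$, substituting in (2) proves (1). $\square$

### 7.3 A small set that is close to most vertices

Let $\operatorname{dist}_T$ denote hop distance in $T$.

**Corollary 7.2.** *For $1\le K\le n$, there is a set $C$, depending on $T$, with $|C|\le K+1$ and*
$$\mathbf E\sum_v\operatorname{dist}_T(v,C)=\tilde O\big((n^4H)^{1/3}K^{-2/3}\big).$$

*Proof.* Root $T$ at a centroid. For $f\in T$, let $n_f\le n/2$ be the number of vertices below $f$. Let $s=n/K$.

Process the vertices from the leaves upward. Whenever the remaining subtree of a vertex has at least $s$ vertices, put that vertex in $C$ and discard the subtree. This selects at most $K$ vertices. Finally, add the root.

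Route every vertex upward until it reaches $C$. At most $\min(n_f,s)$ vertices use the edge $f$, so
$$\sum_v\operatorname{dist}_T(v,C)\le\sum_{f\in T}\min(n_f,s).$$

The edge $f$ belongs to the subtree of Lemma 1.4 if $x_0$ is not below $f$ and one of $x_1,\dots,x_K$ is. Given $T$, this has probability at least
$$\tfrac12\big(1-(1-n_f/n)^K\big)\ge\frac{\min(n_f,s)}{4s}.$$
Hence the expected sum is at most $4s\cdot\tilde O((nHK)^{1/3})$. $\square$

## 8 Bounding the number of slow modes

We first bound $\delta_w$ by effective resistances.

**Proposition 8.1.** *For every nonempty $C\subseteq V$,*
$$\delta_w(q)\le|C|+\frac1{q^2}\sum_v\mu_vR_w(v,C).$$

*Proof.* Let $U=V\setminus C$. Let $\lambda'_i$ be the eigenvalues of the principal submatrix of $M^{-1/2}L_wM^{-1/2}$ on $U$. List both sets of eigenvalues in increasing order. Interlacing gives $\lambda_{i+|C|}\ge\lambda'_i$, so
$$\delta_w(q)\le|C|+\frac1{q^2}\sum_i\frac1{\lambda_i'}=|C|+\frac1{q^2}\sum_{v\in U}\mu_v\big((L_w)_{UU}^{-1}\big)_{vv}.$$
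The diagonal entry on the right is $R_w(v,C)$. $\square$

*Proof of Lemma 4.7.* If $Q>n$, the claim follows from $\delta_w\le n$. Otherwise let $K=\lceil Q\rceil$. Let $C$ be the set from Corollary 7.2 together with a fixed vertex $o$. This set is used only in the analysis. Fix a step in the phase with cap $a$.

**Degrees.** An edge with $c_e\ge a$ has never been reweighted. Every other edge has weight below $3a/2$. Given $T$, the weights of edges outside $T$ are independent with means $c_e$, by Lemma 4.6. A Chernoff bound shows that, with probability at least $1-1/N$,
$$\mu_v=O\big(d_v+a(\deg_T(v)+\log N)\big)\quad\text{for all }v.\tag{4}$$

Let $\mathcal G$ be the event that all edges of $T$ had weight at least $a/2$ when the phase began. It always holds in the first phase, and otherwise it follows from "Progress". The event that (4) or $\mathcal G$ fails contributes $o(1)$ to $\mathbf E[\delta_w(Q)]$. It remains to bound the contributions of the two terms of (4) to Proposition 8.1.

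**Original degrees.** By the "Resistances" property of Lemma 4.2, $R_w(v,o)$ is a martingale along the run. Therefore
$$\mathbf E\sum_vd_vR_w(v,C)\le\sum_vd_v\,\mathbf E[R_w(v,o)]=\sum_vd_vR_c(v,o)\le H.$$

**Heavy edges.** By Rayleigh monotonicity, $R_w(v,C)$ is at most the sum of $1/w_e$ along a shortest path in $T$ from $v$ to $C$. For $e\in T$, the martingale property of $1/w_e$, applied from the start of the phase, gives $\mathbf E[1_{\mathcal G}\,a/w_e\mid T]\le2$. Hence
$$\mathbf E[1_{\mathcal G}\,aR_w(v,C)\mid T]\le2\operatorname{dist}_T(v,C).$$
Charging each tree edge to its child endpoint shows that
$$\sum_v\deg_T(v)\operatorname{dist}_T(v,C)\le n+2\sum_v\operatorname{dist}_T(v,C).$$
Since $K\le n\le H$, the term $n$ is at most $(n^4H)^{1/3}K^{-2/3}$. Corollary 7.2 now gives
$$\mathbf E\Big[1_{\mathcal G}\sum_va(\deg_T(v)+\log N)R_w(v,C)\Big]=\tilde O\big((n^4H)^{1/3}Q^{-2/3}\big).$$

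**Combining the estimates.** By Proposition 8.1,
$$\mathbf E[\delta_w(Q)]=\tilde O\Big(Q+\frac H{Q^2}+\frac{(n^4H)^{1/3}}{Q^{8/3}}\Big).$$
This is $\tilde O(Q)$, because $Q^3\ge H$ and $Q^{11}\ge n^4H$. $\square$

## 9 Lower bounds

We prove Theorem 1.3. The topology and the moving-cut simulation come from [PR00, DHK+12]. We choose the weights so that one random tree carries many bits across the network while the commute time stays small.

Let $\ell$ be a power of two, let $z\in\{0,1\}^\ell$, and let $\gamma=2\cdot10^4\ell^2$. The network $G_z$ has the following parts:

- A complete binary tree with leaves $1,\dots,\ell$, whose edges have weight $\gamma$.
- For each $i\le\ell$, two *wires*. A wire is a path with vertices at positions $1,\dots,\ell$ and edges of weight $\gamma$.
- A unit-weight *spoke* from each wire vertex at position $k$ to leaf $k$.
- For each $i$, an edge $f_i$ of weight $100\ell$ joining the last vertices of the $i$th pair of wires.
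- For each $i$ with $z_i=1$, an edge of weight $\gamma$ joining the first vertices of that pair.

This network has $\Theta(\ell^2)$ vertices and edges, and diameter $O(\log\ell)$.

**Proposition 9.1.** *Sampling a tree of $G_z$ with error at most $1/10$ takes $\Omega(\ell/\log^2n)$ expected rounds for some $z$.*

*Proof.*

**The tree encodes $z$.** If $z_i=1$, the two wires give $R_c(f_i)\le2\ell/\gamma$. Then $\Pr[f_i\in T]\le1/100$. If $z_i=0$, the cut around one of the wires has weight $101\ell$, so $R_c(f_i)\ge1/(101\ell)$. Then $\Pr[f_i\in T]\ge100/101$.

Suppose that an algorithm takes at most $r$ expected rounds for every $z$, and stop it after $10r$ rounds. The vertices at position $\ell$ guess $z_i=1$ if they have not output $f_i$. Each guess is wrong with probability at most $1/100+1/10+1/10<1/4$.

**Little information crosses.** Give each vertex of the binary tree the position of its leftmost leaf. Let $B_k$ be the set of vertices with position at least $k+2$. Fix all random bits. The initial states in $B_0$ do not depend on $z$.

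The states in $B_{k+1}$ after round $k+1$ are determined by the states in $B_k$ after round $k$, together with the messages that enter $B_{k+1}$ from outside $B_k$. Such a message crosses an edge whose endpoints differ in position by at least two. This edge must join an ancestor of leaf $k+1$ to its right child, so there are at most $\log_2\ell$ such messages per round.

If $10r\le\ell-2$, the guesses are therefore determined by the random bits and $O(r\log^2n)$ further bits. For uniform $z$, Fano's inequality shows that guessing each bit with error at most $1/4$ requires at least $\ell/6$ bits of information. Hence $r=\Omega(\ell/\log^2n)$. $\square$

*Proof of Theorem 1.3.*

**Part (a).** Take $\ell=\Theta(h^{1/3})$, small enough that $G_z$ has at most $n$ vertices. Pad it to $n$ vertices with leaves attached to the root by edges of weight $\ell$. The proof of Proposition 9.1 is unaffected.

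From any wire vertex, send a unit flow to the root by splitting it equally over the spokes of that wire. Its energy is at most $1/\ell+3\ell/\gamma$. All other vertices also have resistance $O(1/\ell)$ to the root, so $R=O(1/\ell)$. The volume is $O(\ell^4+n\ell)$. Hence $H=O(\ell^3+n)=O(h)$.

**Part (b).** Give the binary tree unit weights, which changes none of the estimates in Proposition 9.1. Replace each remaining edge of weight $c>1$ by $2c$ paths of length two. Assign each midpoint the smaller position of its two neighbors. When $z_i=0$, keep the corresponding midpoints as leaves attached to the first vertex of one wire. The new network is simple and unweighted, has $\Theta(\ell^4)$ vertices and edges, and has logarithmic diameter.

A spanning tree either contains a path of length two entirely, or contains exactly one of its two edges. So there are $2c\cdot2^{2c-1}$ ways to connect the endpoints through these paths, and $2^{2c}$ ways not to. The ratio is $c$. The event that some path replacing $f_i$ is entirely present therefore has the same probability as $f_i\in T$ in the weighted network. This event is visible at position $\ell$, so the same proof gives $\Omega(\ell/\log^2n)$ rounds.

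**Part (c).** On an $n$-cycle, give one edge $f$ weight $n$, give an opposite edge weight $1$ or $n^3$, and give all other edges weight $n^3$. The tree omits one edge, chosen with probability proportional to its inverse weight. It omits $f$ with probability at most $1/n$ in the first case and at least $1-1/n$ in the second. The endpoints of $f$ cannot distinguish the two cases in fewer than $D-2$ rounds. Stopping the algorithm at ten times its expected number of rounds, as above, finishes the proof. $\square$

## Appendix A: Deferred proof for Section 6

*Proof of Lemma 6.1.* Let $k$ be the number of vertices, and work on $\mathbf 1^\perp$. There the identity is the Laplacian of a complete graph, so $A=S+\lambda I$ is a Laplacian for every $\lambda>0$.

**Reduction to one refinement.** We show below how to turn a Laplacian $\hat A$ with $\hat A/4\preceq A\preceq4\hat A$ into a Laplacian $A'$ with $\frac34A\preceq A'\preceq\frac54A$. The matrix $A'$ is then within a factor of four of $S+(\lambda/2)I$.

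Start from $\lambda=\Lambda$ and $\hat A=\Lambda I$, and alternately refine and halve $\lambda$. After $O(\log n)$ refinements we have $\lambda\le1/\Lambda$. Then $S\preceq A\preceq2S$, and the last $A'$ is the required $\hat S$.

**One refinement.** Let $\mathcal K$ be the set of Laplacians $X\preceq4\hat A$. It contains $A$. For $X\in\mathcal K$, put
$$\Delta(X)=\hat A^{-1/2}(X-A)\hat A^{-1/2},$$
so that $\|\Delta(X)\|\le4$. Let $\eta=1/1000$. We choose $X_1,X_2,\dots\in\mathcal K$ by matrix multiplicative weights.

Given $X_1,\dots,X_i$, let $\Phi=\eta\sum_{l\le i}\Delta(X_l)$. Draw a fresh $k\times O(\log n)$ Johnson–Lindenstrauss matrix $\Omega$, and compute
$$Z_\pm=\hat A^{-1/2}e^{\pm\Phi/2}\Omega.$$
Multiplying a vector by $\Phi$ costs one product with $S$. We will have $i=O(\log n)$, so $\|\Phi\|=O(\log n)$. A Taylor polynomial of polylogarithmic degree therefore computes $Z_\pm$ with negligible error.

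With high probability, the sketch preserves $\|e^{\pm\Phi/2}\hat A^{-1/2}(e_u-e_v)\|^2$ within a factor $1\pm\eta$ for all pairs $u,v$. Edge weights are nonnegative, so simultaneously for every Laplacian $X$,
$$\operatorname{tr}(Z_\pm^\top XZ_\pm)=(1\pm\eta)\,\langle e^{\pm\Phi},\hat A^{-1/2}X\hat A^{-1/2}\rangle.$$

Compute $\operatorname{tr}(Z_\pm^\top AZ_\pm)$ using $O(\log n)$ more products. Choose $X_{i+1}\in\mathcal K$ that matches both values up to a negligible tolerance. This is an explicit semidefinite program, and $A$ is a feasible point. It follows that
$$|\langle e^{\pm\Phi},\Delta(X_{i+1})\rangle|\le9\eta\operatorname{tr}e^{\pm\Phi}.$$

Now use the Golden–Thompson inequality and the bound $e^{\pm\eta\Delta}\preceq I\pm\eta\Delta+\eta^2\Delta^2$. Each of the two traces $\operatorname{tr}e^{\pm\Phi}$ grows by a factor of at most $1+25\eta^2$ per iteration. After $i$ iterations, the average $A'$ of $X_1,\dots,X_i$ satisfies
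$$\|\Delta(A')\|=\frac{\|\Phi\|}{\eta i}\le\frac{\ln k}{\eta i}+25\eta.$$
This is at most $1/16$ for some $i=O(\log n)$. Since $\hat A\preceq4A$, we obtain $\frac34A\preceq A'\preceq\frac54A$. $\square$
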